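\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\X}{\mathbb X}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
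\newcommand{\bP}{\mathbf P}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Col}{Col}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\eord}{e_{\mathrm{ord}}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}

\begin{document}

\title[Darmon points attached to cubic and sextic characters]{On the algebraicity of quaternionic Darmon points attached to cubic and sextic characters of real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Darmon points are $p$-adic points on an elliptic curve $E$ over $\Q$ which are expected to be defined over ring class fields of a real quadratic field $K$. Longo and Vigni, following Bertolini and Darmon, proved this for combinations weighted by certain genus characters. We treat ring class characters $\chi$ of order $3$ and $6$, which cut out non-abelian extensions of $\Q$. Assume that a quadratic twist of $E$ determined by $\chi^3$ has non-zero central value. We show that $L'(E/K,\chi,1)\neq0$ if and only if the $\chi$-weighted Darmon point equals $\lambda$ times the $\chi$-component of a global point of infinite order, with $\lambda^2\in\Q(\chi)^\times$. This is a statement about the whole point, and not only about the Frobenius eigencomponent that Hida families detect.
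\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ with multiplicative reduction at a prime $p$, and let $K$ be a real quadratic field in which $p$ is inert. In \cite{Dar} Darmon attached points of $E(K_p)$ to the ideal classes of the orders of $K$. He conjectured that they are defined over narrow ring class fields and are permuted by Galois in the same way as Heegner points. His construction needs the other bad primes to split in $K$. M. Greenberg \cite{Gr} relaxed this condition by using the cohomology of Shimura curves. The resulting \emph{Darmon points} were shown to be well defined by Dasgupta and Greenberg \cite{DG} and by Longo, Rotger and Vigni (\cite{LRV1}, \cite{LRV2}).

The published algebraicity results concern quadratic characters. Bertolini and Darmon \cite{BD09} proved that, under a sign condition, the combination of Darmon's points weighted by a genus character has a global multiple, of infinite order exactly when $L'(E/K,\chi,1)\neq0$. Longo and Vigni \cite[Theorem 1.1]{LV} proved the same for quaternionic Darmon points. The hypotheses of \cite{BD09} were later weakened by Mok \cite{Mo21} and by Longo, Martin and Hu \cite{LMH}. For characters of higher order, Darmon and Rotger \cite{DRb}, using work of Bertolini, Seveso and Venerucci \cite{BSV}, matched one Frobenius eigencomponent of the point with a Selmer class, under a non-vanishing hypothesis.

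These works share a limitation. The $p$-adic Lie group $E(K_p)$ has dimension two, and the Hida family of $E$ computes only one of the two coordinates of a Darmon point. For a quadratic character the point lies on a coordinate axis, and the sign condition says that it is the accessible one. For other characters both coordinates are expected to be non-zero, so this method alone cannot identify the point.

In this paper we determine both coordinates for characters of order $3$ and $6$. To state the result, let the conductor of $E$ be a square-free integer $N=MDp$ with $MD>1$, and assume throughout that
\begin{itemize}
\item the primes dividing $M$ split in $K$, those dividing $Dp$ are inert, and $D$ has an even number of prime factors (possibly none);
\item $p\geq5$ and the Galois representation on $E[p]$ is surjective, which is automatic if $p\geq11$ by \cite[Theorem 4]{Ma}.
\end{itemize}
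Let $\hat E$ be the pro-$p$ completion of $E(K_p)$ tensored with $\bar\Q_p$. Write $E(K_p)=K_p^\times/q_E^\Z$, let $\log$ be the branch of the logarithm vanishing at $q_E$, and let $x\mapsto\bar x$ be the conjugation of $K_p$. The two coordinates on $\hat E$ are
\[ \log^\pm(x):=\log(x)\pm\log(\bar x). \]
Let $\chi$ be a ring class character of conductor $c$ prime to $N$, and let $H_\chi\subset K_p$ be the field that it cuts out. Given an optimal embedding $\psi$ of conductor $c$ and a global point $\bP\in E(H_\chi)$, define the elements
\[ P_\chi:=\sum_{\mathfrak b\in\mathrm{Pic}^+(\cO_c)}\chi(\mathfrak b)P_{\mathfrak b\star\psi},\qquad \bP_\chi:=\sum_{\sigma\in\Gal(H_\chi/K)}\chi(\sigma)\sigma^{-1}(\bP) \]
of $\hat E$. The Darmon points $P_\psi$ are recalled in \S\ref{sec-darmon}.

Now let $\chi$ have order $3$ or $6$. Then $H_\chi$ contains three conjugate totally real cubic fields; let $F$ be one that is not contained in $\Q_p$. Two Dirichlet characters of order at most $2$ restrict to $\chi^3$, and exactly one of them, say $\delta$, satisfies $\delta(p)=-a_p$, where $a_p:=a_p(E)=\pm1$. We view the group $E^\delta(F)$ of $F$-points of the twist of $E$ by $\delta$ inside $E(H_\chi)$. Our main result, proved in Section \ref{sec-main}, is

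\begin{theorem} \label{main-intro}
Let $\chi$ have order $3$ or $6$ and suppose that $L(E,\delta,1)\neq0$. The following are equivalent.
\begin{enumerate}
\item $L'(E/K,\chi,1)\neq0$.
\item There are a point $\bP\in E^\delta(F)$ of infinite order and a number $\lambda$ with $\lambda^2\in\Q(\chi)^\times$ such that $P_\chi=\lambda\bP_\chi$ in $\hat E$.
\end{enumerate}
When they hold, $P_\chi\neq0$.
\end{theorem}

For instance, if $a_p=-1$ and $L(E,1)\neq0$, the hypothesis is satisfied by every cubic character of every field $K$ as above. Together with \cite{BD09} and \cite{LV}, the theorem also gives information on individual Darmon points.

\begin{corollary} \label{coro-intro}
Suppose that the narrow class group of $K$ has exponent $3$, and let $H$ be the narrow Hilbert class field. If $L(E,\delta,1)\neq0$ and $L'(E/K,\chi,1)\neq0$ for all non-trivial characters $\chi$ of $\Gal(H/K)$, then there is $\bP\in E(H)\otimes\bar\Q$ such that $P_{\mathfrak b\star\psi}=\mathrm{rec}(\mathfrak b)^{-1}(\bP)$ in $\hat E$ for all ideal classes $\mathfrak b$.
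\end{corollary}

Theorem \ref{main-intro} is deduced from two auxiliary results. The first, Theorem \ref{thm-plus} in the text, extends the method of \cite{BD09} and \cite{LV} by means of Heegner points over $F$.

\begin{theorem} \label{plus-intro}
Under the hypotheses of Theorem \ref{main-intro}, there is a point $\bP\in E^\delta(F)$, of infinite order if and only if $L'(E/K,\chi,1)\neq0$, such that $(\log^+P_\chi)^2\in\Q(\chi)^\times\cdot(\log^+\bP)^2$.
\end{theorem}

The second, Theorem \ref{thm-selmer} in the text, ties the two coordinates together. Write $\Sel^\chi$ for the $\chi$-eigenspace of $H^1_f(H_\chi,V_pE)\otimes\bar\Q_p$.

\begin{theorem} \label{selmer-intro}
If $\chi^2\neq1$ then $P_\chi$ lies in the image of the localization map $\Sel^\chi\rightarrow\hat E$.
\end{theorem}

As in \cite{DRb}, the Selmer class comes from the diagonal class of $E$ and two weight one theta series $g,h$ of $K$. The coordinate $\log^-$ is reached in three steps.
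\begin{enumerate}
\item This coordinate is a derivative in the anticyclotomic direction. A real quadratic field has no such direction, but modulo $p^n$ one can be created by allowing ramification at auxiliary primes.
\item The resulting deformations of $g$ and $h$ are not ordinary. We make them ordinary by adding non-dihedral terms, and show that these terms do not affect the Fourier coefficients that compute Darmon points.
\item The explicit reciprocity law then applies. Letting $n$ grow, a local computation recovers both coordinates of the diagonal class.
\end{enumerate}
The use of auxiliary primes goes back to Taylor and Wiles \cite{TW} and resembles the horizontal arguments of Dasgupta and Kakde \cite{DK}. Our intersection formula is a first-order variant of one of Darmon, Harris, Rotger and Venkatesh \cite{DHRV}. First-order deformations of weight one forms were used for related purposes in \cite{DLR} and \cite{DPV}, and the local computation extends the one for $\log^+$ in \cite{BSV}.

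\begin{remark}
Theorem \ref{main-intro} falls short of Darmon's conjecture for $\chi$ in three respects. The conjecture predicts $\lambda\in\Q(\chi)$, whereas we prove this only for $\lambda^2$. When $L'(E/K,\chi,1)=0$ we prove $\log^+P_\chi=0$, but not $\log^-P_\chi=0$. Finally, we need $L(E,\delta,1)\neq0$, without which the Heegner point over $F$ is torsion.

Two analytic inputs are taken from preprints, namely \cite{RY} in Lemma \ref{lemma-periods} and \cite{OAI} in Corollary \ref{coro-aux}. Each serves only to supply one auxiliary twist with non-vanishing $L$-values.
\end{remark}

\section{Darmon points and toric cycles}

\subsection{Notation}

Number fields are subfields of $\bar\Q_p$, and we fix a real embedding of $K$. Characters of finite order are complex valued, and are made $p$-adic by a field isomorphism $\iota:\C\rightarrow\bar\Q_p$. We let $L$ be a large enough finite extension of $K_p$, with ring of integers $\cO$. Reciprocity maps send uniformizers to arithmetic Frobenius elements. We write $\epsilon_K$ for the character of $K$ and $f$ for the newform of $E$.

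Ring class characters always have conductor prime to $N$. Such a character is trivial on $K_p^\times$ and has the same parity at the two real places, which we call its \emph{sign}.

\subsection{Toric cycles on Shimura curves}

Let $B$ be the quaternion algebra over $\Q$ of discriminant $D$. Write $B=K\oplus Kj$ with $jx=\bar xj$ for $x\in K$ and $j^2=-m_0$, where $m_0$ is a positive integer prime to $p$. Choose $u_0\in K_p$ of norm $-m_0$ and let $B\otimes\Q_p$ act on $K_p$ by
\[ (x+yj)w:=xw+yu_0\bar w. \]
The primitive vectors of the lattice $\cO_{K,p}$ form the set $\X:=\cO_{K,p}^\times$.

Let $G:=B^\times/\Q^\times$ and $T:=K^\times/\Q^\times$, viewed as algebraic groups, and let $G^+$ and $T^+$ be their groups of rational points of positive norm. Let $G_0\subset G(\Q_p)$ be the image of the automorphism group of the lattice; it contains $T(\Q_p)$. Denote by $\A'$ the adeles away from $p$ and $\infty$. A compact open subgroup $U\subset G(\A')$ defines the Shimura curve
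\[ Y_U:=(G^+\cap G_0)\backslash\bigl(\mathcal H\times G(\A')/U\bigr), \]
and we write $Y_U(p^r)$ for its cover with $\Gamma_0(p^r)$-structure. A $G_0$-module $\mathcal N$ gives a local system on the orbifold $Y_U$. Its homology $H_i(U,\mathcal N)$ carries Hecke operators $T_m$.

Let $\fc\subset\mathcal H$ be the oriented geodesic fixed by $T^+$. For $\gamma\in G(\A')$ put $U_\gamma:=T(\A')\cap\gamma U\gamma^{-1}$, and let $\fc_\gamma$ be a fundamental arc of $\fc$ for the infinite cyclic group $T^+\cap U_\gamma$. Every $T^+$-equivariant map $\xi:T(\A')/U_\gamma\rightarrow\mathcal N$ defines a cycle
\begin{equation} \label{eq-cycle}
\{\xi,\gamma\}:=\sum_{\ft\in T^+\backslash T(\A')/U_\gamma}(\fc_\gamma\times\ft\gamma U)\otimes\xi(\ft)\in H_1(U,\mathcal N).
\end{equation}

\subsection{An intersection pairing} \label{sec-pairing}

Let $A$ be a finite $\cO$-algebra and $\omega:\Q_p^\times\rightarrow A^\times$ a locally constant character with $\omega(p)=1$. Let $\cA$ be the module of locally constant functions $\phi:\X\rightarrow A$ with $\phi(aw)=\omega(a)^2\phi(w)$ for $a\in\Z_p^\times$. The group $G_0$ acts on it by $(\gamma\phi)(w):=\omega(\det\gamma)\phi(\gamma^{-1}w)$.

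Represent $\beta\in G(\Q_p)$ by a primitive endomorphism of the lattice and put $d(\beta):=\ord_p(\det\beta)$. Suppose that $d(\beta)=r\geq1$ and that $\omega$, $\phi_1$, $\phi_2$ are defined modulo $p^r$. Choose a basis $w,w'$ of the lattice with $\beta w'\equiv0\pmod{p^r}$ and set
\begin{equation} \label{eq-kernel}
\mathcal K_\beta(\phi_1,\phi_2):=\frac{\phi_1(\beta w)\phi_2(w')}{\omega(\det\beta)\,\omega(w\wedge w')^2},\q\quad w\wedge w':=\frac{w\bar w'-\bar ww'}{\sqrt{d_K}}.
\end{equation}
This does not depend on the choices, and $\mathcal K_{\gamma_1\beta\gamma_2^{-1}}(\gamma_1\phi_1,\gamma_2\phi_2)=\mathcal K_\beta(\phi_1,\phi_2)$ for $\gamma_i\in G_0$. So we may pull two classes back to $Y_U(p^r)$ by the two degeneracy maps and intersect them, pairing the coefficients by $\mathcal K$. On chains the resulting pairing is
\[ \bigl[(\fc_1\times\gamma_1U)\otimes\phi_1,(\fc_2\times\gamma_2U)\otimes\phi_2\bigr]_r=\sum_\beta(\fc_1\cdot\beta\fc_2)\,\mathcal K_\beta(\phi_1,\phi_2), \]
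where $\beta$ runs over the elements of $G^+$ with $d(\beta)=r$ and $\beta\gamma_2U=\gamma_1U$. The operators $T_m$ are self-adjoint.

Consider the case $\omega=1$, and let $\cC$ be the module of continuous $\cO$-valued functions on $\X/\Z_p^\times=\mathbb P^1(\Q_p)$. Then $H_1(U,\cC/p^n)=\varinjlim_rH_1(Y_U(p^r),\cO/p^n)$. The operator $U_p$ lowers $r$ when $r>1$, and $[x,y]_{r+1}=[x,U_py]_r=[U_px,y]_r$. Hence $[x,y]:=\lim_i[x,y]_{i!}$ is an $\cO$-valued pairing on $H_1(U,\cC)$, which factors in each variable through the ordinary part of $H_1(Y_U(p),\cO)$.

The $f$-isotypic part of $\varinjlim_UH_1(Y_U(p),L)$ splits under the involution $W_\infty$ as $\pi^+\oplus\pi^-$. Both summands are irreducible representations of $G(\A')$, and Poincar\'e duality pairs one with the other. For a $U$-fixed vector $u\in\pi^\pm$ put $\mu_u:=[\,\cdot\,,u]$. A function of level $r$ is a function on paths of length $r$ in the Bruhat--Tits tree, and $\mu_u$ pairs it with $a_p^r$ times the value of $u$ on the last edge. In other words, $\mu_u$ is integration against the measure-valued class attached to $u$ in \cite[\S2.4]{LV}.

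\subsection{Darmon points on elliptic curves} \label{sec-darmon}

Let $R\subset B$ be an Eichler order of level $M$, and let $\Gamma_0$ and $\Gamma$ be the groups of norm $1$ elements of $R$ and $R[1/p]$. For each sign, multiplicative integration against the measure-valued class of $f$ gives a map
\[ H_1\bigl(\Gamma,\Div^0(K_p-\Q_p)\bigr)\longrightarrow K_p^\times. \]
It sends the image of $H_2(\Gamma,\Z)$ to a lattice commensurable with $q_E^\Z$ (\cite{Dar}, \cite{DG}, \cite{LRV1}). Since $H_1(\Gamma,\Z)$ is finite, the induced map to $\hat E$ extends uniquely to
\[ J:H_1\bigl(\Gamma,\Div(K_p-\Q_p)\bigr)\longrightarrow\hat E, \]
and $J\circ T_m=a_m(f)J$ for $m$ prime to $N$.

Let $\psi:\cO_c\rightarrow R$ be an optimal embedding. Let $\gamma_\psi$ be the image of the fundamental unit of norm $1$, and let $z_\psi$ be the point such that $\psi(\alpha)$ multiplies the column vector $(z_\psi,1)$ by $\alpha$. Then
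\[ P_\psi:=J(\gamma_\psi\otimes z_\psi) \]
is the Darmon point of \cite{LV}, up to a fixed non-zero rational factor. If $R\psi(\mathfrak b)=Rb$ with $b$ of positive norm, one sets $\mathfrak b\star\psi:=b\psi b^{-1}$.

An element of $K$ of negative norm acts as $W_\infty$ and preserves the oriented geodesic $\fc$. So the $\chi$-weighted cycles are eigenvectors for $W_\infty$, with eigenvalue determined by the sign of $\chi$. We label $\pi^\pm$ so that the cycles attached to characters of sign $\epsilon$ pair trivially with $\pi^{-\epsilon}$. For such characters $P_\chi$ is formed using $\pi^\epsilon$.

\subsection{An explicit formula} \label{sec-explicit}

Let $\cB$ be the quotient by the constants of the module of continuous functions $\phi:\X\rightarrow\cO$ such that $\phi(aw)=\phi(w)+c_\phi\log(a)$ for all $a\in\Z_p^\times$, with $c_\phi\in\cO$. There is an exact sequence of $\cO$-flat $G_0$-modules
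\[ 0\longrightarrow\cO\longrightarrow\cC\overset i\longrightarrow\cB\longrightarrow\cO\longrightarrow0. \]
Since $f$ is cuspidal and new at $p$, some polynomial $\fd$ in the $T_m$ is non-zero on $f$ and kills $H_*(U,\cO)$ and all the groups $H_*(U,\cO/p^n)$. Then
\begin{equation} \label{eq-kill}
\text{$\fd^2$ kills the kernel and cokernel of $i:H_1(U,\cC)\rightarrow H_1(U,\cB)$,}
\end{equation}
and the same holds with coefficients modulo $p^n$. Thus $\mu_u$ extends uniquely to an $f$-eigenfunctional on $H_1(U,\cB)$. The functions $\log^\pm\in\cB$ are fixed by $T(\Q_p)$, so we may define
\[ Z_\chi^\pm:=\{\chi^{-1}\cdot\log^\pm,1\}\in H_1(U,\cB). \]
The next result is a form of \cite[Theorem 1.2]{LV}.

\begin{proposition} \label{prop-explicit}
Let $\chi$ have sign $\epsilon$.
\begin{enumerate}
\item Suppose that $\psi$ is the inclusion of $K$, that $U$ is given by $R$, and that $u$ is a rational new vector. Then $\mu_u(Z_\chi^\pm)=r\log^\pm(\bar P_\chi)$, with the same $r\in\Q^\times$ for both signs.
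\item If $P_\chi\neq0$, there is a non-zero $T(\A')$-eigenfunctional $\alpha_\chi$ on $\pi^\epsilon$ such that, for all $U$ and all $U$-fixed $u$,
\[ \mathrm{vol}\bigl(U\cap T(\A')\bigr)\,\mu_u(Z_\chi^\pm)=\alpha_\chi(u)\log^\pm(\bar P_\chi). \]
\end{enumerate}
\end{proposition}

\begin{proof} Let $\Omega$ be the set of $z\in\cO_{K,p}$ with $z\not\equiv\bar z\pmod p$. In coordinates $(x,y)$ on the lattice, $z\mapsto\log^\pm(x-zy)$ is an equivariant map $\Div(\Omega)\rightarrow\cB$. Composing it with $\mu_u$ gives a functional on $H_1(\Gamma_0,\Div(\Omega))$. By the definition of $J$, this functional agrees with a rational multiple of $\log^\pm\circ J$ on the image of $H_1(\Gamma_0,\Div^0(\Omega))$. The difference is an $f$-eigenfunctional on a subgroup of $H_1(\Gamma_0,\Z)$, so it vanishes. Now the linear form $x-z_\psi y$ is a constant times $\bar w$, and $\mathfrak b\star\psi$ corresponds to the term $\ft=\mathfrak b^{-1}$ of \eqref{eq-cycle}. This proves (1).

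Conjugating $R$ and $\psi$ by $G^+$, we can always assume that $\psi$ is the inclusion. The left hand side of (2) is independent of $U$, and for both signs it is a $T(\A')$-eigenfunctional in $u$ with the same character. Such functionals form a space of dimension at most one \cite{Wa}, so (2) follows from (1). \end{proof}

\section{Special values of $L$-functions}

In this section we compute $\log^+P_\chi$. The method is that of \cite{BD07}, \cite{BD09}, \cite{LV} and \cite{Mo11}; the additional ingredient is a comparison of $p$-adic periods over $F$, $K$ and $\Q$.

\subsection{Hida families}

Let $\mathcal U$ be the set of integers $k>2$ with $k\equiv2\pmod{2(p-1)}$ in a small $p$-adic neighbourhood of $2$. For $k\in\mathcal U$, the weight $k$ member of the Hida family $\mathbf f$ of $f$ is the $p$-stabilization of a newform $f_k$ of level $MD$. Write $a_p(k)$ for its $U_p$-eigenvalue and put $\beta_k:=p^{k/2-1}/a_p(k)$. For an Artin representation $\varrho$ with conductor exponent $n$ at $p$, set
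\[ L^*(\varrho,k):=\beta_k^n\det\bigl(1-\beta_k\Fr_p\,|\,\varrho^{I_p}\bigr)\det\bigl(1-\beta_k\Fr_p^{-1}\,|\,\varrho^{I_p}\bigr)L(f_k,\varrho,k/2). \]
We use this only when $\varrho$ is induced from a character $\xi$, and then write $L^*(\xi,k)$. The base changes of $f_k$ to the cubic field $F$ exist by \cite{JPSS}. A character $\xi$ is \emph{exceptional} at $\fp\,|\,p$ if it is unramified there and $\xi(\fp)=a_p^{\deg\fp}$.

These functions depend on $\iota$, a fact which we exploit to keep track of rationality. Call an element $\alpha\in\bar\Q_p$ depending on $\iota$ \emph{absolute} if $\iota^{-1}(\alpha)$ is independent of $\iota$. For functions on $\mathcal U$, write $\phi\sim\phi'$ if $\phi=\eta\phi'$ near $2$, where $\eta$ is analytic and $\eta(2)$ is non-zero and absolute. Thus Gauss sums, square roots of discriminants and the functions $n^{k/2-1}$ with $n$ a $p$-adic unit are all $\sim1$.

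Let $F'$ be one of $\Q$, $K$, $F$, and fix a sign $\epsilon$. We use the Mazur--Kitagawa $p$-adic $L$-functions on the central line in the following form (\cite{GS}, \cite{Mo09}; see also \cite{BDJ}). There is a nowhere vanishing function $\Omega_{F'}$ on $\mathcal U$ such that, for every character $\xi$ of $F'$ of sign $\epsilon$ at all real places and unramified at $MD$,
\[ L_p(\xi,k):=L^*(\xi,k)/\Omega_{F'}(k) \]
extends analytically to a neighbourhood of $2$. The value $L_p(\xi,2)$ is absolute. It vanishes if and only if $\xi$ is exceptional at some prime or $L(E/F',\xi,1)=0$.

\begin{lemma} \label{lemma-periods}
$\Omega_K\sim\Omega_\Q^2$ and $\Omega_F\sim\Omega_\Q\Omega_K$.
\end{lemma}

\begin{proof} Let $\chi_3$ be a cubic character cutting out $KF$. For a Dirichlet character $\xi$ of sign $\epsilon$, with restrictions $\xi_K$ and $\xi_F$, we have
\[ L^*(\xi_K,k)=L^*(\xi,k)L^*(\xi\epsilon_K,k),\qquad L^*(\xi_F,k)=L^*(\xi,k)L^*(\chi_3\xi_K,k). \]
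So it suffices to find one $\xi$, ramified at $p$ and unramified at $MD$, such that $L(E,\xi,1)$, $L(E,\xi\epsilon_K,1)$ and $L(E/K,\chi_3\xi_K,1)$ are all non-zero.

By \cite{RY}, a unitary cuspidal representation of $\mathrm{GL}_4$ over $\Q$ has a non-vanishing central twist by a Dirichlet character of prescribed parity and of conductor prime to any given integer. Apply this to the automorphic induction of $f_K\otimes\chi_3$, twisted by a character of conductor $p$; it is cuspidal because $E$ has no complex multiplication. We get $\xi_0$ of sign $\epsilon$, tamely ramified at $p$, with $L(E/K,\chi_3\xi_{0,K},1)\neq0$. The corresponding cyclotomic $p$-adic $L$-function is then a non-zero Iwasawa function. Hence the non-vanishing persists for all but finitely many twists of $\xi_0$ by characters of the cyclotomic $\Z_p$-extension. By Rohrlich's theorem \cite{Ro}, the other two values are also non-zero for all but finitely many of these twists. \end{proof}

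\subsection{Toric periods in families}

We treat two cases together.
\begin{itemize}
\item[(RM)] $F'=\Q$, $B'=B$, and $K'$ is a real quadratic field.
\item[(CM)] $F'=F$, $B'$ is a totally definite quaternion algebra of discriminant dividing $MD$, and $K'/F$ is a CM extension.
\end{itemize}
We require $K'/F'$ to be unramified at $N$, and a prime dividing $MD$ to be inert in $K'$ exactly when it ramifies in $B'$. Let $\chi'$ be a ring class character of $K'$, of the fixed sign $\epsilon$ in case (RM) and of order at most $2$ in case (CM).

By Hida's control theorem (\cite{LV12}, \cite{Mo11}), the parallel weight family $\mathbf f$ gives a family of measure-valued eigenclasses for $B'$ of Eichler level, which we normalize to be rational in weight $2$. Pair it with the $\chi'$-weighted cycle of optimal embeddings whose coefficient is the function $\langle\Nm_{K'/\Q}w\rangle^{k/2-1}$ on $(\cO_{K'}\otimes\Z_p)^\times$, extended by zero. The result is an analytic function $\vartheta(\chi',k)$, the square root $p$-adic $L$-function of \cite{BD07}, \cite{LV} and \cite{HM}. We collect its known properties.

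\begin{proposition} \label{prop-toric}
\begin{enumerate}
\item There is a function $A_{B'}(k)$, independent of $(K',\chi')$, such that $\vartheta(\chi',k)^2\sim A_{B'}(k)L^*(\chi',k)$.
\item If $\chi'^2=1$, $\chi'$ is nowhere exceptional and $L(E/K',\chi',1)\neq0$, then $\vartheta(\chi',2)\in\Q^\times$.
\item Suppose that exactly one prime $\fp\,|\,p$ of $F'$ is inert in $K'$ and that $\chi'$ is exceptional only there. Then $\vartheta(\chi',2)=0$ and
\[ \tfrac d{dk}\vartheta(\chi',k)_{k=2}\in\Q^\times\cdot\log\bigl(\Nm_{K'_\fp/\Q_p}(y)\bigr). \]
In case (RM), $y=P_{\chi'}$. In case (CM), $y$ is the $\chi'$-component of a Heegner point on $E$, and has infinite order if and only if $L'(E/K',\chi',1)\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof} For $k\in\mathcal U$ the coefficient is a polynomial times the characteristic function of the units. Writing the units in terms of balls and using the $U_\fp$-eigenproperty shows that $\vartheta(\chi',k)$ is the product of three terms: a scalar depending only on the family, the toric period of the Gross--Prasad test vector of $f_k$, and a factor for each $\fp\,|\,p$. With $b:=\beta_k^{\deg\fp}$, this factor is $1-b^2$ if $\fp$ is inert, and $(1-\chi'(\mathfrak P)b)(1-\chi'(\bar{\mathfrak P})b)$ if $\fp=\mathfrak P\bar{\mathfrak P}$. The computation is local at $\fp$; see \cite[\S3]{BD07} and \cite[\S4.2]{LV}.

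The periods for $\chi'$ and $\chi'^{-1}$ differ by a value of $\chi'$ and an Atkin--Lehner sign. By Waldspurger's formula in the explicit form \cite[Theorem 1.8]{CST}, their product is $L(f_k/K',\chi',k/2)$ times a factor independent of $(K',\chi')$, up to elementary factors that are $\sim1$. This gives (1), and the same formula in weight $2$ gives (2).

Part (3) is the case $r=1$ of \cite[Theorem 1.1]{HM}. Let us recall the reason. The derivative of the family extends the weight $2$ class to an eigenfunctional on the homology of the module $\cB$ at $\fp$, so the proof of Proposition \ref{prop-explicit}(1) applies. In case (CM) one replaces $H_1$ by $H_0$, and $J$ by the Abel--Jacobi map of the Shimura curve uniformized by $B'$ at $\fp$. The fixed points of $K'$ are then Heegner points (\cite[\S4]{BD07}, \cite{Mo11}). The last assertion is the Gross--Zagier formula \cite{YZZ}. \end{proof}

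\subsection{Factorization formulas}

We use repeatedly the theorem of Friedberg and Hoffstein \cite{FH}: if finitely many local conditions on a quadratic character of $F'$ force the twist of $E/F'$ to have root number $+1$, then infinitely many characters satisfying them give a non-zero central value.

\begin{proposition} \label{prop-rm}
For every ring class character $\chi$ of $K$ one has $\vartheta(\chi,k)^2\sim L_p(\chi,k)$.
\end{proposition}

\begin{proof} Choose distinct quadratic Dirichlet characters $\delta_1,\delta_2$ of sign $\epsilon$, unramified at $N$, such that
\[ \delta_i(p)=-a_p,\qquad\delta_1\delta_2(v)=\epsilon_K(v)\ \text{ for $v\,|\,MD$},\qquad L(E,\delta_i,1)\neq0. \]
This is possible because the two root numbers are equal, and can be made $+1$ by a choice at one prime dividing $MD$. Let $K'$ be the field of $\delta_1\delta_2$ and $\chi'$ the restriction of $\delta_1$. By Proposition \ref{prop-toric},
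\[ 1\sim\vartheta(\chi',k)^2\sim A_B(k)\Omega_\Q(k)^2L_p(\delta_1,k)L_p(\delta_2,k)\sim A_B(k)\Omega_\Q(k)^2. \]
Lemma \ref{lemma-periods} gives $A_B\Omega_K\sim1$, and the claim follows. \end{proof}

\begin{corollary} \label{coro-aux}
For each sign there is a quadratic ring class character $\chi_2$ of $K$ of that sign such that $\log^+P_{\chi_2}\neq0$.
\end{corollary}

\begin{proof} Consider the quadratic Dirichlet characters $\delta'$ of the given sign, unramified at $N$, such that $\delta'(p)=a_p$ and $L(E,\delta',s)$ has root number $-1$. They have positive density, and for them $L(E,\delta'\epsilon_K,s)$ has root number $+1$. By \cite[Theorem 1.2]{OAI}, which rests on work of Smith, the quadratic twists of analytic rank at least two of any elliptic curve over $\Q$ have density zero. Applying this to $E$ and to its twist by $\epsilon_K$, we find $\delta'$ with $L'(E,\delta',1)L(E,\delta'\epsilon_K,1)\neq0$.

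Then $L_p(\delta'\epsilon_K,2)\neq0$. By \cite[Theorem 5.4]{BD07}, $L_p(\delta',k)$ vanishes to order two at $k=2$, its second derivative being a non-zero multiple of the squared logarithm of a point of infinite order. Let $\chi_2$ be the restriction of $\delta'$ to $K$. By Lemma \ref{lemma-periods} and Proposition \ref{prop-rm}, $\vartheta(\chi_2,k)$ has a simple zero. \end{proof}

\begin{theorem} \label{thm-plus}
Let $\chi$ have order $3$ or $6$ and suppose that $L(E,\delta,1)\neq0$. There are $\bP\in E^\delta(F)$ and $r\in\Q(\chi)^\times$ such that $(\log^+P_\chi)^2=r(\log^+\bP)^2$. The point $\bP$ has infinite order if and only if $L'(E/K,\chi,1)\neq0$.
\end{theorem}

\begin{proof} We have
\begin{equation} \label{eq-artin}
\Ind_F^\Q(\delta_F)=\delta\oplus\Ind_K^\Q(\chi),
\end{equation}
so $L(E/F,\delta_F,s)$ has root number $-1$. Since $L_p(\delta,2)\neq0$, Lemma \ref{lemma-periods} gives $L_p(\delta_F,k)\sim L_p(\chi,k)$. In $F$ we have $p=\fp_1\fp_2$ with $\deg\fp_i=i$, and $\delta_F$ is exceptional only at $\fp_2$. This is the prime given by the inclusion $F\subset K_p$.

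Choose quadratic characters $\xi_1,\xi_2$ of $F$, unramified at $N$ and with $L(E/F,\xi_i,1)\neq0$, as follows.
\begin{itemize}
\item $\xi_1$ agrees with $\delta_F$ at all places dividing $N\infty$ except $\fp_2$, where it differs. This forces root number $+1$.
\item $\xi_2$ has sign $-\epsilon$ at all real places and is nowhere exceptional. Its root number is adjusted at a prime dividing $MD$.
\end{itemize}
Let $K'$ and $K''$ be the CM fields of $\delta_F\xi_2$ and $\xi_1\xi_2$, and let $\chi'$ and $\chi''$ be the restrictions of $\xi_2$ to them. Both $\fp_i$ split in $K''$, whereas in $K'$ the prime $\fp_1$ splits and $\fp_2$ is inert. The same primes dividing $MD$ are inert in $K'$ and in $K''$. Their number is odd because $L(E/K'',\chi'',s)$ has root number $+1$. So they are the ramified primes of a totally definite algebra $B'$.

Proposition \ref{prop-toric} gives $\vartheta(\chi'',k)\sim1$. Since also $L_p(\xi_1,k)\sim1$, we get
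\[ \vartheta(\chi',k)^2\sim\frac{\vartheta(\chi',k)^2}{\vartheta(\chi'',k)^2}\sim\frac{L_p(\delta_F,k)}{L_p(\xi_1,k)}\sim L_p(\chi,k)\sim\vartheta(\chi,k)^2. \]
Let $y$ be the Heegner point for $\chi'$. Then $2y\in E^\delta(F)+E^{\xi_2}(F)$, and the second group is finite by Kolyvagin's method, since $L(E/F,\xi_2,1)\neq0$ (\cite{Ne}, \cite{YZZ}). So a non-zero multiple $\bP$ of $y$ lies in $E^\delta(F)$. By \eqref{eq-artin}, it has infinite order if and only if $L'(E/K,\chi,1)\neq0$.

Comparing second derivatives at $k=2$ gives the formula, with $r$ non-zero and absolute. If both sides vanish we may take $r=1$. Otherwise $r$ depends only on the restriction of $\iota$ to $\Q(\chi)$. Then the complex number $\iota^{-1}(r)$ is fixed by $\mathrm{Aut}(\C/\Q(\chi))$, so it lies in $\Q(\chi)$. \end{proof}

\section{Deformations of theta series and intersection numbers} \label{sec-theta}

In this section and the next, $\chi_1=\chi$ is a ring class character with $\chi^2\neq1$ and $P_\chi\neq0$. We fix $\chi_2$ as in Corollary \ref{coro-aux}, of sign opposite to that of $\chi_1$.

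\subsection{Theta series}

By Tate's lifting theorem, $\chi_1/\chi_2=\varphi_h/\varphi_h'$ for a finite order character $\varphi_h$ of $K$, where the prime denotes Galois conjugation (cf.\ \cite[\S6]{DR17}). On $K_p^\times$ the character $\varphi_h$ factors through the norm, so after a twist by a Dirichlet character it is trivial there. Put $\varphi_g:=\chi_1/\varphi_h$. Then
\[ \varphi_g\varphi_h=\chi_1,\qquad\varphi_g\varphi_h'=\chi_2,\qquad\varphi_g/\varphi_g'=\varphi_h/\varphi_h'=\chi_1\chi_2. \]
Let $\rho_g$ and $\rho_h$ be the induced representations, on $\cO$-lattices $V_g$ and $V_h$. Since $\chi_1\chi_2$ is totally odd, they are odd and residually absolutely irreducible. They correspond to weight one theta series, and $\det\rho_g\det\rho_h=1$.

Choose bases $\be_1,\be_2$ of $V_g$ and $\be_1',\be_2'$ of $V_h$ on which $G_K$ acts by $\varphi_g,\varphi_g'$ and $\varphi_h,\varphi_h'$. We scale them so that $\Fr_p$ acts on $\be_\pm:=\be_1\pm\be_2$ by $\pm1$, and on $\be'_\pm:=\be'_1\pm\be'_2$ by $\pm a_p$.

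Call $\beta=x+yj$ \emph{regular} if $x$ and $y$ are invertible. For such $\beta$ set
\[ \varrho(\beta):=m_0\Nm(y)/\Nm(x),\qquad\eta(\beta):=\varphi_g(x)\varphi_h(y). \]
Over $\Q$ and over each completion, $T\times T$ acts freely on the regular elements of $G$. The map $\varrho$ identifies the orbits with the elements $\neq-1$ of $m_0$ times the group of norms. Moreover
\begin{equation} \label{eq-eta}
\eta(\ft_1^{-1}\beta\ft_2)=\chi_1(\ft_1)^{-1}\chi_2(\ft_2)\eta(\beta).
\end{equation}

\subsection{A test function}

Let $S$ be a finite set of primes, not containing $p$, which contains those dividing $2MDm_0d_K$ and those where $\varphi_g$ or $\varphi_h$ ramifies. Outside $S$ we use the maximal order $\cO_K\oplus\cO_Kj$. We enlarge $S$ so that $\alpha_{\chi_1}$ and $\alpha_{\chi_2}$ are non-zero on vectors that are spherical outside $S$.

Let $\Phi\in C_c^\infty(G(\Q_S))$, extended by the unit of the Hecke algebra outside $S$. By duality, $\Phi\alpha_{\chi_2}$ is a vector of the space on which $\alpha_{\chi_1}$ is defined; this is where the opposite signs are used. Put $\mathcal J(\Phi):=\alpha_{\chi_1}(\Phi\alpha_{\chi_2})$.

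\begin{lemma}
There is a $\Z$-valued $\Phi$ with regular support such that $\mathcal J(\Phi)\neq0$.
\end{lemma}

\begin{proof} By multiplicity one, $\mathcal J$ is a product of non-zero local distributions, which we may study over $\C$. The local representations are tempered, so their toric functionals are integrals of matrix coefficients \cite{Wa}. Hence the distribution at $v$ is given by
\[ \beta\longmapsto\iint_{T(\Q_v)^2}c(\ft_1^{-1}\beta\ft_2)\chi_1(\ft_1)^{\pm1}\chi_2(\ft_2)\,d\ft_1d\ft_2 \]
for a matrix coefficient $c$. This function is locally integrable. Indeed, $c$ is bounded by a multiple of Harish-Chandra's function $\Xi$. The average of $\Xi(\ft_1^{-1}k\beta k'\ft_2)$ over $k,k'$ in a maximal compact subgroup is $\Xi(\ft_1)\Xi(\beta)\Xi(\ft_2)$, and $\Xi$ is integrable on $T(\Q_v)$. The lemma follows because the non-regular elements have measure zero. \end{proof}

Fix such a $\Phi$. Choose $U$, maximal outside $S$, so that $\Phi$ is bi-invariant under $U$ and the $\chi_i$ are trivial on $U\cap T(\A')$. Fix $\fd$ as in \S\ref{sec-explicit}. The integral of $\Phi\eta$ over the $T(\Q_S)^2$-orbit with invariant $\varrho$ is a locally constant function $O_S(\varrho)$. It has compact support in $\prod_{v\in S}(\Q_v-\{0,-1\})$, and we set it equal to $0$ if there is no such orbit. Define
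\[ W(a,a'):=O_S(a'/a)\cdot\mathbf 1_{\Z_S^\times}(a+a'). \]
This function has compact support in $(\Q_S^\times)^2$ and is invariant under the diagonal action of $\Z_S^\times$. So, after scaling $\Phi$, it is a finite $\cO$-linear combination of functions
\begin{equation} \label{eq-W}
(dx,d'x')\longmapsto\varpi(x/x')\qquad(x,x'\in\Z_S^\times),
\end{equation}
where $d,d'$ are positive $S$-units and $\varpi$ is a Dirichlet character unramified outside $S$. Let $\Delta$ be a common denominator of the numbers $d,d'$ that occur, supported on $S$.

\subsection{Auxiliary primes}

Splitting matrices into diagonal and antidiagonal parts identifies the trace zero adjoint representations of both $V_g$ and $V_h$ with
\[ X:=\cO(\epsilon_K)\oplus\Ind_K^\Q(\chi_1\chi_2). \]
The first summand is spanned by $\mathsf Z:=\mathrm{diag}(1,-1)$. The second is irreducible over $L$, because $\chi^2\neq1$. For a set of primes $\Sigma$, let $G_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma\cup\{p,\infty\}$.

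\begin{lemma} \label{lemma-primes}
There is an integer $e$ with the following property. For every $n$ there is a finite set $Q$ of primes, disjoint from $S\cup\{p\}$ and from the primes used in $\fd$, such that
\begin{enumerate}
\item every $\ell\in Q$ is inert in $K$ and satisfies $\ell\equiv-1\pmod p$ and $a_\ell(f)\not\equiv0\pmod p$;
\item $p^e$ kills the cokernel of $H^1(G_{S\cup Q},X/p^n)\rightarrow\bigoplus_{v\in S\cup\{p\}}H^1(\Q_v,X/p^n)$.
\end{enumerate}
\end{lemma}

\begin{proof} Put $Y:=\Hom_\cO(X,\cO)(1)$. Since $\mathrm{SL}_2(\mathbb F_p)$ is perfect, there is $\tau\in G_\Q$ with $\epsilon_K(\tau)=\cyc(\tau)=-1$ and with non-zero trace on $E[p]$. It has the eigenvalue $1$ on both irreducible summands of $Y\otimes L$.

Let $\mathcal G\subset G_S$ be the kernel of the action on $X$, $E[p]$ and $\mu_{p^\infty}$. A central element of $G_S/\mathcal G$ acts on $Y$ by a scalar $\neq1$. Hence a non-zero class $y\in H^1(G_S,Y\otimes L)$ restricts to a non-zero homomorphism on $\mathcal G$. Its image spans a subrepresentation, which cannot lie in $(\tau-1)Y\otimes L$. So $y(\sigma\tau)\notin(\tau-1)Y\otimes L$ for some $\sigma\in\mathcal G$. We can therefore choose finitely many $\tau_i\in\mathcal G\tau$ such that the evaluation map
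\[ H^1(G_S,Y)\longrightarrow\bigoplus_iY/(\tau_i-1)Y \]
has finite kernel. All these modules, and $H^2(G_S,Y)$, are finitely generated. So the kernel of the analogous map for $Y/p^n$ is killed by some $p^e$ independent of $n$.

Let $Q$ consist of primes whose Frobenius elements agree with the $\tau_i$ on the finite extension cut out by $X/p^n$, $E[p]$, $\mu_{p^n}$ and $H^1(G_S,Y/p^n)$. Then (1) holds. By Poitou--Tate duality, the cokernel in (2) is dual to a quotient of the group of classes in $H^1(G_{S\cup Q},Y/p^n)$ that are locally trivial at $Q$. This group is the kernel just considered. \end{proof}

We also write $Q$ for the product of its elements.

\subsection{Ordinary deformations} \label{sec-def}

Take $e$ large enough for Lemma \ref{lemma-primes} and for \S\ref{sec-leading}. Define
\[ A:=\cO[s,t,t']\big/\bigl((s,t,t')^3+(t,t')^2\bigr),\qquad\fa:=(s,t,t'),\qquad A_n:=A/p^n, \]
and let $\omega(x):=\exp(p^es\log x)$ for $x\in\Z_p^\times$.

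Let $b\in Z^1(\Q_p,\cO(\epsilon_K))$ be a cocycle whose restriction to $K_p$ corresponds to $p^e\log^-$ by class field theory. Let $o\in\Hom(G_{\Q_p},\cO)$ correspond to $p^e\ord_p$. On $V_g$ define $\mathsf N\be_-:=\be_+$, $\mathsf N\be_+:=0$ and $\mathsf H\be_\pm:=\pm\be_\pm$, and define $\mathsf N$ on $V_h$ in the same way. Consider the local deformations
\begin{equation} \label{eq-local}
(1+tb\mathsf N+t'o\mathsf H)\rho_g,\qquad(1+tb\mathsf N)\rho_h.
\end{equation}
They preserve the lines spanned by $\be_+$ and $\be'_+$, with unramified quotients.

In the basis $\be_1,\be_2$ the matrices $\mathsf N-\frac12\mathsf Z$ and $\mathsf H$ are antidiagonal. So Lemma \ref{lemma-primes} gives representations of $G_{S\cup Q}$ over $A_n$,
\[ \rho_{g,n}=\bigl(1+\tfrac12tb_n\mathsf Z+t\xi_g+t'\xi_g'\bigr)\rho_g,\qquad\rho_{h,n}=\bigl(1+\tfrac12tb_n\mathsf Z+t\xi_h\bigr)\rho_h, \]
which restrict to \eqref{eq-local} at $p$. Here $\xi_g,\xi_g',\xi_h$ are antidiagonal cocycles, and the cocycle $b_n$ is locally trivial at $S$. Put
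\[ \nu:=1+\tfrac12tb_n|_{G_K}. \]
As an idele class character, $\nu$ is trivial on the ideles of $\Q$ and on $K_v^\times$ for $v\in S$. It is unramified outside $Qp$, and $\nu_p^2=1+p^et\log^-$.

For positive integers $a$ prime to $S$ and to $Qp$, let $g_n(a)$ and $h_n(a)$ be the coefficients of the Dirichlet series of $\rho_{g,n}$ and $\rho_{h,n}$. Let $g_\nu(a)$ and $h_\nu(a)$ be the sums of $\varphi_g\nu$ and $\varphi_h\nu$ over the ideals of norm $a$. Extend all four functions by zero. Writing $a_0$ for the prime-to-$S$ part of $a$, define
\[ \Theta_n:=\sum_{a,a'\in\Q_{>0}}W(a,a')\,\omega(a)\,g_n(a_0)h_n(a_0')\,q^{\Delta(a+a')}\in A_n[\![q]\!]. \]
The next lemma says that $\Theta_n$ does not see the antidiagonal terms.

\begin{lemma} \label{lemma-parity}
The series $\Theta_n$ is unchanged if $g_n,h_n$ are replaced by $g_\nu,h_\nu$.
\end{lemma}

\begin{proof} At a split prime, the antidiagonal terms do not change the characteristic polynomial of Frobenius. At an inert prime $v$ the determinant is unchanged and the trace lies in $(t,t')$. So $g_n(v^i)=g_\nu(v^i)$ for even $i$, and $g_n(v^i)\in(t,t')$ for odd $i$. Since $(t,t')^2=0$, we have $g_n(a)=g_\nu(a)$ if $\epsilon_K(a)=1$. If $\epsilon_K(a)=-1$ then $g_n(a)\in(t,t')$ and $g_\nu(a)=0$. The same holds for $h$.

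If $W(a,a')\neq0$, the positive number $a'/(m_0a)$ is a local norm at every $v\in S$. The product formula then gives $\epsilon_K(a_0)=\epsilon_K(a_0')$. If this sign is $+1$ the two terms agree, and if it is $-1$ they both vanish. \end{proof}

We use the modularity theorem of Wiles, Taylor--Wiles and Diamond (\cite[Theorem 3.3]{Wi}, \cite{TW}, \cite{Di}; see also \cite[\S3]{Bo}) in the following form. Let $\bar\rho$ be odd, modular, absolutely irreducible over $\Q(\mu_p)$, ordinary and $p$-distinguished. Consider its ordinary deformations that are unramified outside $\Sigma\cup\{p\}$ and have fixed determinant on inertia away from $p$. Their universal ring is a reduced local factor of Hida's Hecke algebra, on which $U_v=0$ for $v\in\Sigma$.

This applies to $\bar\rho_g$ and $\bar\rho_h$, which are unramified at $p$ with opposite Frobenius eigenvalues. Taking $\Sigma=S\cup Q$, we get Hecke algebras $\T_g,\T_h$ and eigenforms $\mathbf g,\mathbf h$ over them. Their Galois representations $V_{\mathbf g},V_{\mathbf h}$ specialize both to $\rho_g,\rho_h$ and to $\rho_{g,n},\rho_{h,n}$.

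Let $k,k_g,k_h$ be the three weight variables. Put $\theta:=q\frac d{dq}$, and let $[p]$ denote $p$-depletion. By \eqref{eq-W}, $\eord\Theta_n$ is the specialization at $(k,k_g,k_h)=(2+2p^es,1,1)$ of an integral linear combination of the $\Lambda$-adic forms
\begin{equation} \label{eq-triple}
\eord\Bigl(\theta^{(k-k_g-k_h)/2}(\mathbf g\otimes\varpi)^{[p]}(q^{\Delta d})\cdot(\mathbf h\otimes\varpi^{-1})(q^{\Delta d'})\Bigr).
\end{equation}
These have tame level $\Gamma_0(N_1Q^2)$, where $N_1$ is supported on $S$ and is independent of $n$ and $e$. We take $N_1$ divisible by the prime-to-$p$ conductor of every cuspidal representation occurring in $H_1(Y_U(p),L)$.

\subsection{The intersection formula}

Let $\cA$ be the module of \S\ref{sec-pairing} for the pair $(A_n,\omega)$, and put
\[ \phi_1(w):=\omega(\Nm w)\nu_p(w)^{-2},\qquad\phi_2(w):=\omega(\Nm w). \]
Let $\gamma_Q\in G(\A')$ be an integral element of norm $\ell$ at each $\ell\in Q$, and trivial elsewhere. Define
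\[ \cZ_1:=\{(\chi_1\nu^2)^{-1}\cdot\phi_1,\gamma_Q\},\qquad\cZ_2:=\{\chi_2\cdot\phi_2,1\}\quad\text{in $H_1(U,\cA)$}. \]

\begin{proposition} \label{prop-intersection}
There is $C_n\in A_n^\times$ such that, for all large $r$ and all $m$ prime to $S$ and to $Qp$,
\[ [\cZ_1,T_m\Phi\cZ_2]_r=C_n\,\omega(m)^{-1}a_{\Delta Qmp^r}(\Theta_n). \]
\end{proposition}

\begin{proof} Replace $\varphi_g,\varphi_h$ by $\varphi_g\nu,\varphi_h\nu$ in the definition of $\eta$. This changes nothing at $S$, and \eqref{eq-eta} now holds with $\chi_1\nu^2$ in place of $\chi_1$. Let $\Phi_v$ be the characteristic function of $\gamma_QU_v$ if $v\in Q$, and the function defining $T_m$ if $v\notin S\cup Q\cup\{p\}$.

Non-regular elements of $G(\Q)$ have $d(\beta)=0$, so they do not contribute. Unfolding the two cycles and using \eqref{eq-eta}, the left hand side becomes
\begin{equation} \label{eq-unfold}
\sum_{\substack{\beta\in T^+\backslash G^+/T^+\\ d(\beta)=r}}(\fc\cdot\beta\fc)\,\mathcal K_\beta(\phi_1,\phi_2)\prod_{v\neq p,\infty}\eta_v(\beta)^{-1}O_v\bigl(\varrho(\beta)\bigr).
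\end{equation}
Here $O_v$ is the orbital integral of $\Phi_v\eta_v$, for the measures giving volume one to $U_{\gamma_Q}$ and $U_1$, and the places of $S$ are grouped together. Write $\varrho(\beta)=a'/a$ with $a+a'=Qmp^r$. We compute the factors in turn.

\emph{At infinity.} We may represent $\beta=x+yj$ by the matrix with rows $(x,y)$ and $(-m_0\bar y,\bar x)$, and $\fc$ by the imaginary axis. The endpoints of $\beta\fc$ are $y/\bar x$ and $-x/(m_0\bar y)$. So the geodesics meet exactly when $a,a'>0$. In that case $\fc\cdot\beta\fc=\mathrm{sgn}(xy)=\eta_\infty(\beta)^{-1}$, up to a fixed sign.

\emph{At $p$.} The condition $d(\beta)=r$ means that $a$ and $a'$ are units, and we may take $x,y$ to be units. With $w,w'$ as in \eqref{eq-kernel}, modulo $p^r$ we have
\[ yu_0\equiv-xw'/\bar w',\qquad\beta w\equiv\sqrt{d_K}\,(w\wedge w')\,x/\bar w'. \]
Since $\nu_p$ has odd order and is trivial on $\Q_p^\times$, it follows that
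\begin{equation} \label{eq-nu}
\nu_p(\beta w)^2=\nu_p(xw')^2=\nu_p(xyu_0).
\end{equation}
Also $\Nm(x)/\det\beta=a/(a+a')$. Hence $\mathcal K_\beta(\phi_1,\phi_2)$ is a fixed unit times $\omega(a/m)\eta_p(\beta)^{-1}$.

\emph{At $\ell\in Q$.} The torus acts transitively on the neighbours of the base vertex of the tree. So the orbit of $\beta$ meets $\gamma_QU_\ell$ exactly when $a,a'$ are $\ell$-adic units, and it does so in a set of volume one. By the computation \eqref{eq-nu} at $\ell$, the value $\eta_\ell(\beta)$ depends only on the image of $\beta$ modulo $\ell$, which is a line. So $\eta_\ell$ is constant on $\gamma_QU_\ell$, and $O_\ell$ is a fixed unit when it is non-zero.

\emph{At the other primes outside $S$.} The integral points $x+yj$ of the orbit with the prescribed norm fall into classes of volume one. These are indexed by the pairs of ideals $\bigl((x),(y)\bigr)$ of norms $a\Z_v$ and $a'\Z_v$. So the product of these $O_v$ is $g_\nu(a_0)h_\nu(a_0')$.

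Now $\prod_v\eta_v(\beta)=1$. By Hasse's norm theorem, a positive $\varrho$ that occurs everywhere locally comes from a rational orbit, and each such orbit gives two terms of \eqref{eq-unfold}. Therefore \eqref{eq-unfold} is a fixed unit times
\[ \omega(m)^{-1}\sum_{a+a'=Qmp^r}W(a,a')\,\omega(a)\,g_\nu(a_0)h_\nu(a_0'), \]
and we conclude by Lemma \ref{lemma-parity}. \end{proof}

\subsection{The leading term} \label{sec-leading}

Let $\T$ be the Hecke algebra generated by the good $T_m$ on ordinary $\Lambda$-adic cusp forms of tame level $\Gamma_0(N_1)$, localized at the maximal ideal of $f$. It is \'etale over $\Lambda$ at the point $f$. So, for $e$ large and $k=2+2p^es$, the Hida family is a homomorphism $\mathbf f:\T\rightarrow\cO[\![s]\!]$. Moreover there is $\mathbf t\in\T\otimes_\Lambda\cO[\![s]\!]$ such that $T_m\mathbf t=\mathbf f(T_m)\mathbf t$ for all $m$, and $\mathbf f(\mathbf t)$ is non-zero at $s=0$.

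For $\ell\in Q$ we have $\ell\not\equiv1\pmod p$, and the ratio of the Frobenius eigenvalues on $E[p]$ is not $\ell^{\pm1}=-1$. Hence every lift of $E[p]$ is unramified at $\ell$, and $\T$ is also the localized Hecke algebra of level $N_1Q^2$. So $\mathbf t$ acts integrally at that level. Let $\fd$ act on forms through the operators $\omega(m)^{-1}T_m$. Then
\[ \mathcal L_n:=a_{\Delta Q}\circ\mathbf t\,\fd^8 \]
is an integral $\mathbf f$-eigenfunctional.

\begin{proposition} \label{prop-leading}
There are $C\in L^\times$, independent of $n$, and units $c_n\in\cO^\times$ such that
\[ \mathcal L_n(\eord\Theta_n)=c_n\,C\,s\bigl(s\log^+\bar P_\chi-t\log^-\bar P_\chi\bigr)\quad\text{in $A_n$}. \]
\end{proposition}

\begin{proof} Represent $\mathbf t$, including the localization, by a finite combination $\mathbf t_n$ of the operators $\omega(m)^{-1}T_m$. Use the same symbol for the corresponding combination of the $T_m$ on homology. By Proposition \ref{prop-intersection}, the left hand side is a unit times $[\fd^4\cZ_1,\mathbf t_n\Phi\,\fd^4\cZ_2]_r$, for $r$ a large factorial.

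Let $\cA^0\subset\cA$ consist of the functions that are constant modulo $\fa$. Both $\cZ_i$ have coefficients in $\cA^0$. Since $\cA^0/\fa\cA=\cO/p^n$, the class $\fd\cZ_i$ comes from $H_1(U,\fa\cA)$. Let
\[ \cZ_i'\in H_1(U,\cC/p^n)\otimes\fa/\fa^2 \]
be the leading term of such a preimage. As $\fa^3=0$, the pairing of two classes from $H_1(U,\fa\cA)$ depends only on their leading terms.

Taking linear terms is an equivariant map $\partial:\cA^0\rightarrow(\cB/p^n)\otimes\fa/\fa^2$, and $i(\cZ_i')=\fd\,\partial\cZ_i$. The factor $\nu^{-2}(\ft)$ changes linear terms only by constants, which vanish in $\cB$. Summing over the translates of $\gamma_Q$ by the torus amounts to applying $T_Q$. Hence
\[ \partial\cZ_1=p^eT_Q\bigl(sZ^+_{\chi_1}-tZ^-_{\chi_1}\bigr),\qquad\partial\cZ_2=p^esZ^+_{\chi_2}. \]
For each of these three cycles $Z$, use \eqref{eq-kill} to choose $\tilde Z\in H_1(U,\cC)$ with $i(\tilde Z)=\fd^2Z$, independently of $n$. By \eqref{eq-kill} modulo $p^n$,
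\[ \fd^3\cZ_1'=p^e\fd^2T_Q\bigl(s\tilde Z^+_{\chi_1}-t\tilde Z^-_{\chi_1}\bigr),\qquad\fd^3\cZ_2'=p^es\,\fd^2\tilde Z^+_{\chi_2}. \]

It remains to compute the numbers $[T_Q\tilde Z_{\chi_1}^\pm,\fd^4\mathbf t_n\Phi\tilde Z_{\chi_2}^+]\in\cO$, with $\mathbf t_n$ taken at $s=0$. On the ordinary part of $H_1(Y_U(p),L)$, the operator $\fd^4\mathbf t_n$ is a non-zero multiple of the projector onto the $f$-isotypic part, and this multiple is independent of $n$. By Proposition \ref{prop-explicit}(2), the numbers are therefore a fixed non-zero multiple of
\[ a_Q(f)\,\mathcal J(\Phi)\,\log^+(P_{\chi_2})\,\log^\pm(\bar P_{\chi_1}). \]
The first factor is a unit, and the next two are non-zero. \end{proof}

\section{Darmon points and Selmer classes}

\subsection{Diagonal classes}

Let $\mathbf V$ be the self-dual twist of the Galois representation of $\mathbf f$ over $\cO[\![s]\!]$. Over $\mathcal R:=\cO[\![s]\!]\hat\otimes\T_g\hat\otimes\T_h$ define
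\[ \mathbf W:=\mathbf V\otimes V_{\mathbf g}\otimes V_{\mathbf h}\otimes\langle\cyc\rangle^{(2-k_g-k_h)/2}. \]
Each of the first three factors has an ordinary line at $p$. Let $\cF\subset\mathbf W$ be the \emph{balanced} submodule, spanned by the tensors with at least two factors in these lines. It has a rank one quotient coming from $\mathbf V^-\otimes V_{\mathbf g}^+\otimes V_{\mathbf h}^+$. By our choice of $\be_+$ and $\be_+'$, the group $G_{\Q_p}$ acts on this quotient by a residually trivial character $\Psi$.

The maximal pro-$p$ quotient of $G_{\Q_p}$ is free on two generators $\sigma_1,\sigma_2$. For functions $z,z'$ on it put $z'\wedge z:=z'(\sigma_1)z(\sigma_2)-z'(\sigma_2)z(\sigma_1)$. If $\kappa\in H^1(\Q_p,\cF)$ projects to the cocycle $z$ with values in $\mathcal R(\Psi)$, define
\[ \Col(\kappa):=(\Psi-1)\wedge z\in\mathcal R. \]
This map commutes with base change. Let $\mathcal I\subset\mathcal R$ be the ideal of all $\Col(\kappa)$, where $\kappa$ runs over the classes whose image in $H^1(\Q_p,\mathbf W)$ comes from $H^1(\Q,\mathbf W)$.

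\begin{proposition} \label{prop-reciprocity}
Let $\mathcal L$ be an $\cO[\![s]\!]$-valued $\mathbf f$-eigenfunctional on the ordinary cusp forms of tame level $\Gamma_1(N_1Q^2)$. Then the value of $\mathcal L$ on each form \eqref{eq-triple} lies in $\mathcal I$.
\end{proposition}

\begin{proof} This is the explicit reciprocity law of Darmon--Rotger and Bertolini--Seveso--Venerucci. We recall it and check that no denominators appear.

Let $\mathbb H$ be the ordinary $\Lambda$-adic Tate module of the tower $X_1(N_1Q^2p^r)$, localized away from the Eisenstein maximal ideals. The cycles of \cite[\S2]{DRa} define an integral class in the first cohomology over $\Q$ of the self-dual twist of $\mathbb H^{\hat\otimes3}$. Consider a triple of residually irreducible, $p$-distinguished Hida families whose tame characters have trivial product. It is proved in \cite{DRa} that the projection of the class to such a triple is balanced at $p$. By \cite[Theorem 5.1]{DRa} (see also \cite{BSV}), for all test vectors $\breve{\mathbf f},\breve{\mathbf g},\breve{\mathbf h}$, its Perrin-Riou regulator paired with Ohta's differentials is the $\breve{\mathbf f}$-coefficient of $\eord\bigl(\theta^{(k-k_g-k_h)/2}\breve{\mathbf g}^{[p]}\cdot\breve{\mathbf h}\bigr)$.

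Ohta's isomorphisms are integral \cite{Oh}. They identify the Dieudonn\'e modules of the two graded pieces of $\mathbb H$ with the module of $\Lambda$-adic cusp forms and with its dual. By \cite{Ca}, each local factor of $\mathbb H$ is the tensor product of the rank two representation over the algebra of good Hecke operators with a module on which Galois acts trivially. Hence $\mathcal L$ and the two forms in \eqref{eq-triple} are induced by Galois equivariant maps from $\mathbb H$ to $\mathbf V$, $V_{\mathbf g}\otimes\varpi$ and $V_{\mathbf h}\otimes\varpi^{-1}$. These maps give a class $\boldsymbol\kappa\in H^1(\Q,\mathbf W)$.

The cited results apply on each irreducible component of the reduced ring $\mathcal R$. So $\boldsymbol\kappa$ comes locally from $H^1(\Q_p,\cF)$, provided that $H^1(\Q_p,\mathbf W/\cF)$ is torsion-free over the weight algebra. For this it suffices that no graded piece of $\mathbf W/\cF$ become trivial modulo a height one prime. Three of the four pieces are residually non-trivial. The fourth could become trivial only on a component of $k+k_g+k_h=4$ on which the product of the three $U_p$-eigenvalues is $1$. Taking logarithmic derivatives would force $a_p(k)=a_p\exp(\gamma(k-2))$ for a constant $\gamma$. Then $a_p(2+2i)=\pm a_p(2+i)^2$, which contradicts the equality $|a_p(k)|=p^{(k-1)/2}$ for $k\in\mathcal U$.

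The regulator of $\boldsymbol\kappa$ is thus the stated value of $\mathcal L$, up to a unit. On the component of the trivial character, the regulator is integral and functorial in the coefficients \cite[Theorem 8.2.3]{KLZ}. So it is pulled back from the universal residually trivial character, which is defined over $\mathcal R_0=\Z_p[\![X_1,X_2]\!]$ by $\sigma_i\mapsto1+X_i$. There the cohomology is $\mathcal R_0^2/\mathcal R_0\cdot(X_1,X_2)$, and every linear form on this module is a multiple of $\Col$. \end{proof}

\subsection{A local computation}

Let $\cF_A$ be the balanced module over $A$ built from $\mathbf V$ and the local deformations \eqref{eq-local}. It does not depend on $n$. Modulo $\fa$ it is a submodule of $T_pE\otimes V_g\otimes V_h$.

\begin{lemma} \label{lemma-local}
Let $\kappa\in H^1(\Q_p,\cF_A)$ satisfy $\Col(\kappa)\in\fa^2$. Restrict $\kappa\bmod\fa$ to $K_p$ and take the coefficient of $\be_1\otimes\be_1'$. The result is the Kummer class of an element $x\in\hat E$, and
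\[ \Col(\kappa)=C's\,(s\log^+x-t\log^-x) \]
for a constant $C'\neq0$.
\end{lemma}

\begin{proof} We invert $p$, and identify homomorphisms on local Galois groups with homomorphisms on multiplicative groups. Put $l:=p^e\log$. Twisting both $\mathbf V$ and $V_h$ by the unramified quadratic character if necessary, we may assume $a_p=1$. Modulo $s^2$, the local representation $\mathbf V$ has a basis $v^+,v^-$ with
\[ \sigma v^+=\cyc(\sigma)(1-sl(\sigma))v^+,\qquad\sigma v^-=(1+sl(\sigma))v^-+\zeta(\sigma)v^+, \]
where $\zeta\bmod s$ is the Kummer cocycle of $q_E$. That the branch of the logarithm appearing here kills $q_E$ is the theorem of Greenberg and Stevens \cite{GS}. Hence $\Psi\equiv1+sl+t'o\pmod{\fa^2}$. Represent $\kappa$ by a cocycle
\[ z\cdot v^-\be_+\be'_++x_1\cdot v^+\be_+\be'_++x_2\cdot v^+\be_-\be'_++x_3\cdot v^+\be_+\be'_-, \]
and denote reduction modulo $\fa$ by a superscript $0$.

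The linear term of $\Col(\kappa)$ is $(sl+t'o)\wedge z^0$. Since $l$ and $o$ form a basis of $\Hom(\Q_p^\times,L)$, we get $z^0=0$. So the $x_i^0$ are Kummer classes over $K_p$, and $x=x_1^0+x_2^0+x_3^0$. Conjugation fixes $x_1^0$ and negates $x_2^0$ and $x_3^0$.

Write $z\equiv sz_s+tz_t+t'z_{t'}\pmod{\fa^2}$; the coefficients are homomorphisms. Over $K_p$, the $v^+\be_+\be'_+$-component of the cocycle relation reads
\[ dx_1+(t'o-sl)\cup x_1^0+\zeta\cup z+tb\cup(x_2^0+x_3^0)\equiv0\pmod{\fa^2}. \]
Take classes in $H^2(K_p,L(1))$, and use $\zeta\cup z=-z\cup\zeta$ and local reciprocity. This gives
\begin{equation} \label{eq-z}
2z_s(q_E)=-p^e\log^+x,\qquad2z_t(q_E)=p^e\log^-x.
\end{equation}
Since $l(q_E)=0$, the linear form $z'\mapsto l\wedge z'$ is a non-zero multiple of $z'\mapsto z'(q_E)$. Modulo $t'$ we have $\Col(\kappa)=s\,l\wedge(sz_s+tz_t)$, so \eqref{eq-z} gives the formula modulo $t'$. The formula is to be read modulo $t'$, and is used only in that form. \end{proof}

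\subsection{Passage to the limit}

\begin{theorem} \label{thm-selmer}
If $\chi^2\neq1$ then $P_\chi$ lies in the image of $\Sel^\chi\rightarrow\hat E$.
\end{theorem}

\begin{proof} We may assume $P_\chi\neq0$. Apply Proposition \ref{prop-reciprocity} to the composition of $\mathcal L_n$ with the trace from $\Gamma_1(N_1Q^2)$ to $\Gamma_0(N_1Q^2)$. The valuation of the degree of this trace is independent of $n$, because $p\nmid\ell(\ell-1)$ for $\ell\in Q$.

Specialize the resulting class both to $A_n$ and to the point $(f,g,h)$ over $\cO$. Let $\mathcal M\subset H^1(\Q_p,\cF_A/\fa)$ be the submodule of classes whose image in $H^1(\Q_p,T_pE\otimes V_g\otimes V_h)$ is global. By Proposition \ref{prop-leading} there is $C''\neq0$ such that, for every $n$, some $\kappa_n\in H^1(\Q_p,\cF_A/p^n)$ has the following two properties:
\begin{itemize}
\item $\Col(\kappa_n)=C''s\,(s\log^+\bar P_\chi-t\log^-\bar P_\chi)$ in $A_n$;
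\item $\kappa_n\bmod\fa$ is the reduction of an element of $\mathcal M$.
\end{itemize}
The classes with these properties form an inverse system of non-empty finite sets. Let $\kappa\in H^1(\Q_p,\cF_A)$ lie in its limit. Then $\kappa\bmod\fa$ belongs to $\mathcal M$, which is closed, being a submodule of a finitely generated $\cO$-module. By Lemma \ref{lemma-local}, the $\be_1\otimes\be_1'$-coefficient of $\kappa\bmod\fa$ is the Kummer class of a non-zero multiple of $\bar P_\chi$.

The group $G_K$ acts on $\be_1\otimes\be'_1$ by $\chi$. So $\bar P_\chi$ is the localization of a class in $H^1(K,V_pE\otimes\chi)$. This class satisfies the Kummer condition at $p$, and the local cohomology vanishes at all other places. It therefore lies in $\Sel^{\chi^{-1}}$. Applying $a_p\Fr_p$, which acts on $\hat E$ by conjugation, gives a class in $\Sel^\chi$ that localizes to $P_\chi$. \end{proof}

\section{Algebraicity results for Darmon points on elliptic curves} \label{sec-main}

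Let $\chi$ have order $3$ or $6$ and suppose that $L(E,\delta,1)\neq0$. By the theorem of Gross--Zagier and Kolyvagin, $E^\delta(\Q)$ is finite.

\begin{lemma} \label{lemma-global}
Let $\bP\in E^\delta(F)$ have infinite order. Then $\log^+\bP\neq0$, and $\log^+\bP_\chi$ lies in $\Q(\chi)^\times\cdot\log^+\bP$.
\end{lemma}

\begin{proof} Let $\bP_1,\bP_2,\bP_3$ be the conjugates of $\bP$ on $E^\delta$, numbered so that $\bP_2=\bP$ and $\bP_1$ is defined over $\Q_p$. Viewed on $E$, they satisfy $\Fr_p\bP_1=-a_p\bP_1$ and $\Fr_p\bP_2=-a_p\bP_3$. Since $\log^+R=\log(R+a_p\Fr_pR)$ for $R\in E(K_p)$, we get
\[ \log^+\bP_1=0,\qquad\log^+\bP_2=-\log^+\bP_3=\log(\bP_2-\bP_3). \]
Hence $\log^+\bP_\chi=\frac13[H_\chi:K](1-\zeta_3)\log^+\bP$ for a primitive cube root of unity $\zeta_3$.

If $\log^+\bP=0$ then $\bP_2-\bP_3$ is torsion, and by conjugation all the $\bP_i$ agree modulo torsion. Then $3\bP$ is congruent modulo torsion to a point of the finite group $E^\delta(\Q)$, a contradiction. \end{proof}

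\begin{proof}[Proof of Theorem \ref{main-intro}] Let $\bP$ be the point of Theorem \ref{thm-plus}.

Suppose first that $L'(E/K,\chi,1)\neq0$. Then $\bP$ has infinite order, and by \eqref{eq-artin} the curve $E^\delta$ has analytic rank one over $F$. The Gross--Zagier formula and Kolyvagin's method over totally real fields (\cite{YZZ}, \cite{Ne}) show that $H^1_f(F,V_pE^\delta)$ has dimension one. By \eqref{eq-artin} and Shapiro's lemma, $\dim\Sel^\chi\leq1$. By Lemma \ref{lemma-global}, the image of $\Sel^\chi$ in $\hat E$ is therefore the line spanned by $\bP_\chi$.

Theorem \ref{thm-selmer} now gives $P_\chi=\lambda\bP_\chi$ for some $\lambda\in\bar\Q_p$. Applying $\log^+$, and using Theorem \ref{thm-plus} and Lemma \ref{lemma-global}, we obtain
\[ \lambda^2=\frac{(\log^+P_\chi)^2}{(\log^+\bP_\chi)^2}\in\Q(\chi)^\times. \]
This proves (2) and shows that $P_\chi\neq0$.

Conversely, assume (2). Then $\log^+P_\chi\neq0$ by Lemma \ref{lemma-global}. So the point of Theorem \ref{thm-plus} has infinite order, whence $L'(E/K,\chi,1)\neq0$. \end{proof}

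\begin{proof}[Proof of Corollary \ref{coro-intro}] Here $\delta\in\{1,\epsilon_K\}$. Let $w_{MD}$ be the Atkin--Lehner eigenvalue of $f$ at $MD$. Since $\delta(p)=-a_p$, the root number of $L(E,\delta,s)$ is $-w_{MD}\delta(-MD)$, and it equals $+1$ by hypothesis. So the trivial character of $K$ satisfies the sign condition of \cite{BD09} and \cite[Theorem 1.1]{LV}, and the corresponding sum of Darmon points has a multiple in $E(K)$.

By Theorem \ref{main-intro}, for every other $\chi$ the point $P_\chi$ comes from the $\chi$-eigenspace of $E(H)\otimes\bar\Q$. Let $\bP$ be the sum of these global elements over all $\chi$, divided by $[H:K]$. The claim follows by Fourier inversion. \end{proof}

\end{document}
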